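\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{conj}[mainthm]{Conjecture}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ten}{Ten}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\pr}{pr}
\newcommand{\C}{\mathrm{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\ZZ}{\mathrm{Z}}
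\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\la}{\lambda}

\begin{document}

\title[Brauer characters and coprime actions]{Brauer characters, coprime actions\\ and the permutation lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Navarro's conjecture that, when $A$ acts coprimely on a finite group $G$, the number of $A$-invariant irreducible $\ell$-Brauer characters of $G$ is the number of irreducible $\ell$-Brauer characters of $\C_G(A)$. This was previously known for $\ell>3$. We deduce it from a sharp form of Brauer's permutation lemma. Given a set $\pi$ of primes other than $\ell$, a finite group $E$ acts isomorphically on the irreducible Brauer characters and on the $\ell$-regular classes of every $(\pi\cup\{\ell\})$-group on which it acts if and only if $E/\rO_{\pi'}(E)$ is cyclic. We also extend this to actions that involve Frobenius twists and duality.
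\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $\ell$ a prime. The set $\IBr(G)$ of irreducible $\ell$-Brauer characters has the same size as the set $\Cl_{\ell'}(G)$ of $\ell$-regular conjugacy classes. By Brauer's permutation lemma, each automorphism of $G$ fixes equally many elements of the two sets. For a group $A$ of automorphisms the two numbers of fixed points can differ. However, if $A$ acts \emph{coprimely}, that is $\gcd(|A|,|G|)=1$, then both the $A$-stable classes and the $A$-invariant ordinary irreducible characters of $G$ correspond to those of $\C_G(A)$, the latter through the Glauberman--Isaacs correspondence (see \cite[\S13]{Is76}). Navarro \cite{Na94} asked for the modular analogue. We write $\IBr_A(G)$ for the set of $A$-invariant elements of $\IBr(G)$.

\begin{conj}[Navarro 1994]\label{conj}
If $A$ acts coprimely on $G$, then
$$|\IBr_A(G)|=|\IBr(\C_G(A))|.$$
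\end{conj}

For $\ell$-solvable $G$ this is a theorem of Uno \cite{Un83}. Sp\"ath and Vallejo \cite{SV16} reduced the general case to an \emph{inductive Brauer--Glauberman condition} on simple groups. That condition was checked for several families by Navarro, Sp\"ath and Tiep \cite{NST17}, and its part concerning fake Galois actions was settled by Farrell and Ruhstorfer \cite{FR21}. Feng and Sp\"ath \cite[Thm.~3]{FS23} then derived Conjecture~\ref{conj} from a strong form of Geck's conjecture on unitriangular decomposition matrices. Recently Feng and Wu \cite{FW26} verified the inductive condition at good primes without using unitriangularity, and proved Conjecture~\ref{conj} for $\ell>3$. We remove all restrictions.

\begin{mainthm}\label{thm-nav}
Conjecture~\ref{conj} holds for every prime $\ell$.
\end{mainthm}

Coprimality is in fact more than is needed. The next theorem gives the exact condition.

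\begin{mainthm}\label{thm-sharp}
Let $\pi$ be a set of primes not containing $\ell$. The following are equivalent for a finite group $E$.
\begin{enumerate}[\rm(i)]
\item $E/\rO_{\pi'}(E)$ is cyclic.
\item For every finite $(\pi\cup\{\ell\})$-group $G$ and every homomorphism $E\to\Out(G)$, the $E$-sets $\IBr(G)$ and $\Cl_{\ell'}(G)$ are isomorphic.
\end{enumerate}
\end{mainthm}

Note that $\ell\in\pi'$. So the two actions are isomorphic whenever $\gcd(|E|,|G|)$ is a power of $\ell$, and also when $E$ has a normal subgroup of this kind with cyclic quotient. Both Brauer's lemma and Conjecture~\ref{conj} are special cases.

One can also allow Galois actions. Let $\cH_G$ be the subgroup of $(\Z/|G|_{\ell'}\Z)^\times$ generated by $\ell$ and $-1$. It acts on $\Cl_{\ell'}(G)$ by power maps, and on $\IBr(G)$ by Frobenius twists and duality.

\begin{mainthm}\label{thm-gal}
Let $G$ be a finite group and $\pi$ the set of prime divisors of $|G|$ other than $\ell$. If $E\le\Out(G)\times\cH_G$ and $E/\rO_{\pi'}(E)$ is cyclic, then the $E$-sets $\IBr(G)$ and $\Cl_{\ell'}(G)$ are isomorphic.
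\end{mainthm}

\begin{maincor}\label{cor-gal}
Let $G$ and $\pi$ be as in Theorem~\ref{thm-gal}, and let $A\le\Aut(G)$ have order prime to $|G|$. If $E\le\N_{\Aut(G)}(A)\times\cH_G$ and $E/\rO_{\pi'}(E)$ is cyclic, then there is an $E$-equivariant bijection
$$\IBr_A(G)\to\IBr(\C_G(A)).$$
In particular, over any finite field of characteristic $\ell$, the number of $A$-invariant absolutely irreducible representations of $G$ is the number of absolutely irreducible representations of $\C_G(A)$.
\end{maincor}

We do not go through the inductive condition. Instead of comparing $G$ with $\C_G(A)$, we compare two decompositions of one space of class functions into lines, one given by the Brauer characters and the other by the classes. We pass from one to the other along a normal series. Extension cocycles then twist both sides in the same way, so no fake Galois action is needed. For Theorems~\ref{thm-nav} and~\ref{thm-sharp}, the classification of finite simple groups enters only through the shape of their automorphism groups (Lemma~\ref{lem-aut}). Theorem~\ref{thm-gal} also needs Deligne--Lusztig theory. Our bijections come from counting fixed points. We do not obtain a canonical correspondence, nor one that is equivariant for the whole of $\N_{\Aut(G)}(A)$.

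Several tools are adapted from earlier work. Our frames are the monomial sets of Dress \cite{Dr71}, and Proposition~\ref{prop-def} is an analogue, for sets of primes, of a theorem of Baumann \cite{Ba11}. Conlon's theorem is also a main tool in \cite{FW26}. Proposition~\ref{prop-GH} carries the basic set argument of Geck and Hiss \cite{GH91} over to a coset, using Lusztig induction for disconnected groups \cite{DM94}. We apply it after a restriction of scalars as in \cite{Di99}.

In \S\ref{sec-pre} we fix notation and define an equivalence relation on frames. In \S\ref{sec-def} we show that it survives taking fixed vectors under a normal subgroup. Brauer characters and classes on a single coset are compared in \S\ref{sec-coset}, and the main results are proved in \S\ref{sec-main}. The last section, \S\ref{sec-Lie}, proves a lemma on groups of Lie type that is used only for Theorem~\ref{thm-gal} and Corollary~\ref{cor-gal}.

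\section{Preliminaries}\label{sec-pre}

\subsection{Some notation}
Our reference for Brauer characters and their Clifford theory is \cite[Chaps.~2 and~8]{Na98}. Let $\cO$ be the localization of the ring of algebraic integers at the maximal ideal used to define Brauer characters. Irreducible $\overline\F_\ell$-characters are linearly independent, so $\IBr(G)$ is an $\cO$-basis of the $\cO$-valued class functions on the set $G_{\ell'}$ of $\ell$-regular elements.

We fix a set $\sigma$ of primes, which in the end will be $\pi'$. Write $\pi(G)$ for the set of prime divisors of $|G|$. We call $G$ an \emph{almost $\sigma'$-group} if $\pi(G)\cap\sigma\subseteq\{\ell\}$. A finite group $U$ is \emph{cyclic modulo $\sigma$} if $U/\rO_\sigma(U)$ is cyclic. This property passes to subgroups and quotients.

We also fix a subgroup $\cH$ of $\langle-1,\ell\rangle\le\Q^\times$. For Theorems~\ref{thm-nav} and~\ref{thm-sharp} one may take $\cH=1$ throughout. An element $\gamma=(\alpha,k)$ of $\Aut(G)\times\cH$ acts on $G_{\ell'}$ by $\gamma g=\alpha(g)^k$, and on functions by $(\gamma f)(g)=f(\gamma^{-1}g)$. This action permutes $\IBr(G)$.

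We use Glauberman's lemma \cite[Lemma~3.24]{Is08} in the following form. If $M$ acts coprimely on an abelian group $B$, and $B\rtimes M$ acts on a set on which $B$ is transitive, then the fixed points of $M$ form a single non-empty $\C_B(M)$-orbit. We also need the following.

\begin{thm}[Conlon \cite{Co68}, see {\cite[Thm.~3.5.5]{Bo00}}]\label{conlon}
Let $P,P'$ be finite sets acted on by a finite group $H$. The permutation modules $\F_\ell P$ and $\F_\ell P'$ are isomorphic if and only if $|P^U|=|P'^U|$ for all $U\le H$ that are cyclic modulo $\ell$.
\end{thm}

\subsection{Automorphisms of simple groups}

\begin{lem}\label{lem-aut}
Let $S$ be a non-abelian finite simple group.
\begin{enumerate}[\rm(i)]
\item $\Aut(S)$ has a normal $\pi(S)$-subgroup $J$ with cyclic quotient.
\item Let $H_0\unlhd H$ be finite groups with $H/H_0$ cyclic. If $U\le H$ is cyclic modulo $\sigma$, then $U/(\rO_\sigma(U)\cap H_0)$ is cyclic.
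\item If $S$ is an almost $\sigma'$-group and $U\le\Aut(S)$ is cyclic modulo $\sigma$, then $U$ is cyclic modulo $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $S$ is alternating, sporadic or the Tits group, then $\Out(S)$ is a $2$-group and we take $J=\Aut(S)$. Otherwise we use \cite[Thm.~2.5.12]{GLS98}. The inner-diagonal automorphisms form a normal $\pi(S)$-subgroup. The quotient is either cyclic or the direct product of a cyclic group with a group of graph automorphisms. The latter has order $2$, or order $6$ in type $\mathsf D_4$, so it is a $\pi(S)$-group.

(ii) Put $M=\rO_\sigma(U)$. The group $U/(M\cap H_0)$ embeds in $U/M\times H/H_0$, so it is abelian. It is an extension of the cyclic $\sigma'$-group $U/M$ by the cyclic $\sigma$-group $M/(M\cap H_0)$. Hence it is cyclic.

(iii) Apply (ii) with $H_0=J$, noting that $\rO_\sigma(U)\cap J$ is an $\ell$-group.
\end{proof}

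\subsection{Frames}

\begin{defn}
Let $H$ be a finite group and $V$ a finite-dimensional $\CC H$-module. An \emph{$H$-frame} of $V$ is a set $X$ of one-dimensional subspaces, called lines, such that
\begin{itemize}
\item $H$ permutes $X$ and $V=\bigoplus_{D\in X}D$;
\item for each $D\in X$, the linear character $\omega_D$ by which the stabilizer $H_D$ acts on $D$ has $\sigma'$-order.
\end{itemize}
For $X'\subseteq X$ we write $\CC X'$ for the sum of the lines in $X'$.
\end{defn}

A $\sigma$-element that stabilizes a line of a frame acts trivially on that line. Every finite $H$-set gives a frame of its permutation module. Frames can be added, tensored, restricted and induced in the obvious way. Every frame is a sum of frames $\Ind_{H'}^H\omega$, where $\omega$ is a linear character of $\sigma'$-order of a subgroup $H'$. The isomorphism classes of these form a basis of a $\Q$-algebra $B(H)$.

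Let $M\le H$ be a $\sigma$-subgroup, $u\in\N_H(M)$ and $U=M\langle u\rangle$. We define
$$t_{M,u}(X)=\operatorname{trace}\bigl(u\mid\CC X^M\bigr)=\sum_{D\in X^U}\omega_D(u).$$
The group $U$ is cyclic modulo $\sigma$, and $t_{M,u}$ does not change if we replace $M$ by $\rO_\sigma(U)$. Each $t_{M,u}$ is a ring homomorphism $B(H)\to\CC$. Let $I(H)$ be the intersection of all their kernels. We write $X\sim Y$ if $X-Y\in I(H)$.

\begin{lem}\label{lem-basic}
\begin{enumerate}[\rm(i)]
\item The ideals $I(H)$ are preserved by induction and by restriction along any group homomorphism.
\item Let $H\to\bar H$ be surjective. Every pair $(\bar M,\bar u)$ as above in $\bar H$ is the image of such a pair $(M,u)$ in $H$. Hence an element of $B(\bar H)$ lies in $I(\bar H)$ if and only if its inflation lies in $I(H)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The claim on restriction is clear. For $H'\le H$, the number $t_{M,u}(\Ind_{H'}^HX)$ is the sum of the $t_{M^g,u^g}(X)$ over the cosets $gH'$ fixed by $M\langle u\rangle$.

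(ii) Choose $U\le H$ minimal among the subgroups mapping onto $\bar M\langle\bar u\rangle$. The kernel $R$ of $U\to\bar H$ lies in the Frattini subgroup of $U$, so it is nilpotent. Thus $\rO_{\sigma'}(R)$ is a normal Hall $\sigma'$-subgroup of the preimage of $\bar M$ in $U$. By the Schur--Zassenhaus theorem it has a complement $M$, unique up to conjugacy. The Frattini argument gives $U=R\,\N_U(M)$, so $M\unlhd U$. Take for $u$ any preimage of $\bar u$ in $U$.
\end{proof}

By (ii), the relation $\sim$ makes sense for any group acting through a finite quotient, and it depends only on the linear transformations induced. We use this freely.

\begin{lem}\label{lem-wr}
If $X\sim Y$ as $H$-frames, then $X^{\otimes m}\sim Y^{\otimes m}$ as frames for $H\wr\mathfrak S_m$.
\end{lem}

\begin{proof}
Let $U=M\langle u\rangle\le H\wr\mathfrak S_m$, with $M$ a normal $\sigma$-subgroup of $U$. Since $t_{M,u}$ is multiplicative, we may assume that $U$ is transitive on the $m$ factors. Let $U_1$ be the stabilizer of the first factor and $M_1=M\cap U_1$. The $U$-fixed lines of $X^{\otimes m}$ correspond to the lines $D\in X^{U_1}$. On the line corresponding to $D$, the group $U$ acts by $\omega_D$ composed with the transfer $U\to U_1/[U_1,U_1]$.

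Put $d=|U:U_1M|$ and $c=|M:M_1|$, and choose $w\in U_1\cap u^dM$. Then $U_1=M_1\langle w\rangle$. As $U/M$ is abelian, the transfer of $u$ is congruent to $u^{dc}$ modulo $M$, hence to $w^c$ modulo $M_1$. Therefore
$$t_{M,u}(X^{\otimes m})=\sum_{D\in X^{U_1}}\omega_D(w)^c .$$
Since $c$ is a $\sigma$-number, some Galois automorphism raises all roots of unity of $\sigma'$-order to the power $c$. The right-hand side is the image of $t_{M_1,w}(X)$ under this automorphism. The same holds for $Y$.
\end{proof}

\subsection{Two frames of one module}
Let $X$ and $Y$ be $H$-frames of the same module $V$. For a $\sigma$-subgroup $T\le H$, let
$$\pr_T\colon\CC X^T\to\CC Y^T$$
be the restriction of the projection of $V$ along the lines in $Y\setminus Y^T$. It commutes with $\N_H(T)$.

Suppose in addition that we are given an $H$-stable $\cO$-submodule $\Lambda$ of $V$ that has a basis with one vector in each line of $X$, and also a basis with one vector in each line of $Y$. We then call $T$ \emph{unimodular} if $\pr_T$ maps $\Lambda\cap\CC X^T$ bijectively onto $\Lambda\cap\CC Y^T$. For example, $T$ is unimodular if it acts trivially on $V$. Part (ii) of the next lemma is the usual Brauer quotient argument.

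\begin{lem}\label{lem-pr}
\begin{enumerate}[\rm(i)]
\item Let $M$ be a normal $\sigma$-subgroup of $U=M\langle u\rangle\le H$. Let $T\le M$ be normal in $U$ with $U/T$ cyclic. If $\pr_T$ is bijective, then $t_{M,u}(X)=t_{M,u}(Y)$.
\item Given $\Lambda$, a $\sigma$-subgroup $T$ is unimodular whenever $\rO^\ell(T)$ is.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A generator of $U/M$ lifts to a generator of $U/T$, so $U=T\langle v\rangle$ for some $v\in uM$. Then $t_{M,u}=t_{T,v}$, and $\pr_T$ commutes with $v$.

(ii) We can choose the two bases of $\Lambda$ so that $T$ permutes them. The matrix $(a_{ij})$ of $\pr_{\rO^\ell(T)}$ and its inverse $(b_{ji})$ have entries in $\cO$ and are invariant under the $\ell$-group $T/\rO^\ell(T)$. If $i$ and $i'$ are fixed by $T$, then $\delta_{ii'}=\sum_ja_{ij}b_{ji'}$ is congruent modulo $\ell\cO$ to the same sum taken over the fixed $j$ only. The same holds with the two matrices interchanged. So the submatrix of $(a_{ij})$ on the fixed indices is invertible over the local ring $\cO$. This submatrix is the matrix of $\pr_T$.
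\end{proof}

\section{Fixed vectors under a normal subgroup}\label{sec-def}

Let $R\unlhd H$ and let $X$ be an $H$-frame. If $O$ is the $R$-orbit of $D\in X$, then $(\CC O)^R$ is a line when $\omega_D$ is trivial on $R_D$, and is zero otherwise. The lines obtained in this way form an $H/R$-frame $X/R$ of $(\CC X)^R$. This defines a linear map $B(H)\to B(H/R)$. It can be computed in stages along normal subgroups of $H$ contained in $R$, and
\begin{equation}\label{eq-ind}
(\Ind_{H'}^HX)/R\cong\Ind_{H'R/R}^{H/R}\bigl(X/(R\cap H')\bigr)\qquad\text{for } H'\le H.
\end{equation}

\begin{prop}\label{prop-def}
If $R\unlhd H$ is an almost $\sigma'$-group, then $b/R\in I(H/R)$ for all $b\in I(H)$.
\end{prop}

\begin{proof}
We use induction on $|H|$, and may assume that $R$ is a minimal normal subgroup. In the first two cases below we show that each map $X\mapsto t_{\bar M,\bar u}(X/R)$ is a linear combination of the maps $t_{M,u}$.

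\smallskip
\emph{Case 1: $R$ is a $\sigma$-group.} Let $M$ be the preimage of $\bar M$ and $u$ a preimage of $\bar u$. Every $R$-orbit gives a line of $X/R$. Hence $\CC(X/R)^{\bar M}=(\CC X')^R$, where $X'=\{D\in X\mid M_DR=M\}$. For $h\in Ru$ and an $h$-stable subgroup $Q\le M$, let $s_{Q,h}(X)$ be the sum of the $\omega_D(h)$ over the $h$-fixed lines $D$ with $M_D=Q$. Then
$$t_{\bar M,\bar u}(X/R)=\frac1{|R|}\sum_{h\in Ru}\ \sum_{QR=M}s_{Q,h}(X),\qquad t_{Q,h}=\sum_{Q\le Q'\le M}s_{Q',h},$$
where $Q$ and $Q'$ run over $h$-stable subgroups. M\"obius inversion of the second formula gives the claim.

\smallskip
\emph{Case 2: $R$ is an abelian $\sigma'$-group.} Lift $(\bar M,\bar u)$ to $(M,u)$ by Lemma~\ref{lem-basic}, and put $C=\C_R(M)$. Let $O$ be an $M$-stable $R$-orbit in $X$. By Glauberman's lemma, $O^M$ is a single $C$-orbit. For $D\in O^M$ we have $R_D=C_D\times[R_D,M]$, and $\omega_D$ is trivial on the second factor. So $(\CC O)^R$ and $(\CC O^M)^C$ are both zero or both lines. In the second case the projection from one to the other is non-zero. Thus $\CC(X/R)^{\bar M}\cong(\CC X^M)^C$ as $\N_H(M)$-modules, and
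$$t_{\bar M,\bar u}(X/R)=\frac1{|C|}\sum_{h\in Cu}t_{M,h}(X).$$

\smallskip
\emph{Case 3: $R$ is non-abelian.} We first construct a rational combination $\Theta$ of $H$-sets such that
\begin{equation}\label{eq-theta}
\Theta\in I(H),\qquad \Theta/R\in I(H/R),\qquad\text{the one-point set has coefficient $1$ in $\Theta$.}
\end{equation}
Let $S$ be a simple factor of $R$. Put $H_1=\N_H(S)$ and $A=H_1/\C_H(S)\le\Aut(S)$. The table of marks of $A$ is non-singular. So there are finite $A$-sets $P,P'$ with $|P^U|=|P'^U|$ for all $U<A$, but $|P^A|\ne|P'^A|$. Since $A$ is not solvable, Theorem~\ref{conlon} gives $\F_\ell P\cong\F_\ell P'$. Taking $S$-coinvariants gives $\F_\ell[P/S]\cong\F_\ell[P'/S]$. By Theorem~\ref{conlon} again, $P/S$ and $P'/S$ have equally many fixed points under each subgroup of $A$ that is cyclic modulo $\ell$.

Let $\Ten P$ be the $H$-set of $H_1$-equivariant maps $H\to P$. It is a product of copies of $P$, one for each simple factor of $R$, and each factor acts only on its own copy. Hence $(\Ten P)/R\cong\Ten(P/S)$. For $U\le H$ we have
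$$|(\Ten P)^U|=\prod_{g\in H_1\backslash H/U}|P^{H_1\cap{}^gU}|.$$
If $U$ is cyclic modulo $\sigma$, then by Lemma~\ref{lem-aut}(iii) the image of $H_1\cap{}^gU$ in $A$ is cyclic modulo $\ell$. It follows that $\Ten P\sim\Ten P'$ and $\Ten(P/S)\sim\Ten(P'/S)$. Also $|(\Ten P)^H|=|P^A|$. So
$$\Theta=\frac{\Ten P-\Ten P'}{|P^A|-|P'^A|}$$
satisfies \eqref{eq-theta}.

Now let $I_0$ be the span of the $\Ind_{H'}^HI(H')$ with $H'<H$. By induction and \eqref{eq-ind}, we have $I_0/R\subseteq I(H/R)$. For $b\in I(H)$, write $b=b(1-\Theta)+b\Theta$. The element $1-\Theta$ is a combination of sets $H/H'$ with $H'<H$, so $b(1-\Theta)\in I_0$. The element $b\Theta$ is a combination of elements
$$\Theta\cdot\Ind_{H'}^H\omega=\Ind_{H'}^H(\omega\cdot\Res^H_{H'}\Theta).$$
These lie in $I_0$ if $H'<H$. If $H'=H$, then $\omega$ is trivial on the perfect group $R$, so $(\omega\Theta)/R=\omega\cdot(\Theta/R)\in I(H/R)$. Hence $b/R\in I(H/R)$.
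\end{proof}

\section{Brauer characters on a coset}\label{sec-coset}

\subsection{The two frames}
In this section $K=N\langle x\rangle$ is an almost $\sigma'$-group, where $N\unlhd K$ and $x$ is $\ell$-regular. We fix an $\ell'$-subgroup $Z\le N\cap\ZZ(K)$ and $\la\in\Irr(Z)$. Note that $K/N$ and $Z$ are $\sigma'$-groups.

Let $V=V(Nx)$ be the space of complex functions $f$ on $Nx\cap K_{\ell'}$ that are invariant under $N$-conjugation and satisfy $f(zg)=\la(z)f(g)$ for $z\in Z$. Let $\Lambda$ be the set of $\cO$-valued functions in $V$. The stabilizer $\cA(Nx)$ of $N$, $Z$, $\la$ and $Nx\cap K_{\ell'}$ in $\Aut(K)\times\cH$ acts on $V$ and $\Lambda$. The subgroup $\Inn(K)$ acts trivially, because $K=N\langle g\rangle$ for every $g\in Nx$.

For an $\ell$-regular class of $K/Z$ contained in $Nx/Z$, the functions in $V$ supported on its preimage form a space of dimension at most one. The non-zero spaces form a frame $Y=Y(Nx)$.

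Each $x$-invariant $\theta\in\IBr(N\mid\la)$ has an extension $\hat\theta$ to $K$, unique up to a factor $\mu\in\IBr(K/N)$. The function equal to $\hat\theta$ on $Nx$ and to zero elsewhere is
$$\frac1{|K/N|}\sum_\mu\mu(x)^{-1}\mu\hat\theta .$$
So the restrictions $\hat\theta|_{Nx}$, one for each $\theta$, are linearly independent. The remaining elements of $\IBr(K\mid\la)$ are induced from proper subgroups containing $N$, so they vanish on $Nx$. Extending functions by zero, we see that the $\hat\theta|_{Nx}$ form an $\cO$-basis of $\Lambda$. The lines $D_\theta=\CC\hat\theta|_{Nx}$ form a second frame $X=X(Nx)$. Here the stabilizer of a line acts on it through values $\mu(x)$, which have $\sigma'$-order.

\begin{prop}\label{prop-ab}
If $N/Z$ is abelian, then $X\sim Y$ for $\cA(Nx)$.
\end{prop}

\begin{proof}
Let $B$ be the largest abelian $\ell'$-quotient of $K/Z$. It is a $\sigma'$-group on which $\cA(Nx)$ acts by automorphisms. The classes in $Nx/Z$ are cosets of $[N/Z,x]$, the derived subgroup of $K/Z$. So we may identify $Y$ with a subset of $B$. The group $\Irr(B)$ acts on $V$ by multiplication. It permutes $X$, and it acts on the lines of $Y$ by pairwise distinct characters.

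Let $D\in X$, let $O$ be its $\Irr(B)$-orbit, and let $\Sigma\subseteq Y$ be its support. The $\Irr(B)$-module generated by $D$ is $\CC O=\CC\Sigma$. Thus $X$ and $Y$ are partitioned into matching parts $O$ and $\Sigma$. The stabilizer of $D$ in $\Irr(B)$ consists of the characters that are constant on $\Sigma$, that is, trivial on $B_0=\langle\Sigma\Sigma^{-1}\rangle$. Hence $\Irr(B_0)$ acts regularly on $O$. Since $|\Sigma|=|O|=|B_0|$, the set $\Sigma$ is a coset of $B_0$.

Let $M$ be a $\sigma$-subgroup of a finite quotient through which $\cA(Nx)$ acts on $K_{\ell'}$. Suppose that $M$ stabilizes $\Sigma$, or equivalently $O$. By Glauberman's lemma, $\Sigma^M$ is a coset of $\C_{B_0}(M)$ and $O^M$ is an orbit of $\Irr(B_0)^M$. As $B_0=\C_{B_0}(M)\times[B_0,M]$, restriction identifies $\Irr(B_0)^M$ with $\Irr(\C_{B_0}(M))$. So, up to non-zero row and column factors, the matrix of $\pr_M$ on this part is the character table of $\C_{B_0}(M)$. Parts that are not $M$-stable contain no $M$-fixed lines. Thus $\pr_M$ is bijective, and $t_{M,u}(X)=t_{M,u}(Y)$ for all $u$ normalizing $M$.
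\end{proof}

\subsection{Products of simple groups}

\begin{prop}\label{prop-nonab}
If $N/Z$ is a direct product of non-abelian simple groups, then $X\sim Y$ for $\cA(Nx)$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to the case where $\langle x\rangle$ is transitive on the simple factors.}
For each $\langle x\rangle$-orbit of simple factors, take the preimage in $N$ of their product. Call these subgroups $N_1,\dots,N_m$. They centralize each other by the three subgroups lemma. Put $o=|K|_{\ell'}$ and $K_j=N_j\rtimes\langle x_j\rangle$, where $x_j$ has order $o^2$ and acts as $x$. The subgroup $K_0=(\prod_jN_j)\langle(x_1,\dots,x_m)\rangle$ of $\prod_jK_j$ maps onto $K$ by
$$(a_jx_j^i)_j\mapsto a_1\cdots a_mx^i .$$
The kernel is an $\ell'$-group. The fibres of $\prod_jN_jx_j\to Nx$ are the cosets of $\{(z_j)\in Z^m\mid z_1\cdots z_m=1\}$. So pulling back functions gives identifications
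$$V=\bigotimes_jV(N_jx_j),\qquad X=\bigotimes_jX(N_jx_j),\qquad Y=\bigotimes_jY(N_jx_j).$$
The second holds because two extensions to $K_0$ of a Brauer character of $\prod_jN_j$ are proportional on each coset.

Let $(\alpha,k)\in\cA(Nx)$. Then $\alpha$ permutes the $N_j$, and $\alpha(x)=a_1\cdots a_mx^{k'}$ with $a_j\in N_j$ and $kk'\equiv1\bmod o^2$. Write $(a_jx_j^{k'})^o=b_jx_j^{k'o}$ with $b_j\in N_j$. From $x^o=\alpha(x)^o=1$ we get $b_1\cdots b_m=1$. So each $b_j$ lies in $Z$, and $(a_jx_j^{k'})^{o^2}=1$. If $\alpha(N_i)=N_j$, it follows that $\alpha|_{N_i}$ extends to an isomorphism $\alpha_i\colon K_i\to K_j$ with $x_i\mapsto a_jx_j^{k'}$. Together the $\alpha_i$ define an automorphism of $K_0$ that lifts $\alpha$. Therefore $(\alpha,k)$ acts on $V$ as the tensor product of the maps $V(N_ix_i)\to V(N_jx_j)$ induced by the $(\alpha_i,k)$.

Use such maps to identify the tensor factors that lie in one orbit. Then $\cA(Nx)$ acts through a direct product of wreath products of groups $\cA(N_jx_j)$ with symmetric groups. By Lemmas~\ref{lem-basic} and~\ref{lem-wr}, it is enough to treat each coset $N_jx_j$.

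\smallskip
\emph{Step 2: the transitive case.} Assume now that $\langle x\rangle$ permutes the $n$ simple factors transitively, and let $S$ be one of them. After factoring out $\ker\la$ we may assume that $Z$ is cyclic. Let $\hS$ be the derived subgroup of the preimage of $S$ in $N$. It is quasi-simple with cyclic centre $Z\cap\hS$. Let $e$ be the $\ell'$-part of the product of $|K|$ and the order of the universal covering group of $S$. This is a $\sigma'$-number.

Let $H\le\Aut(K)\times(\Z/e\Z)^\times$ be the image of the stabilizer of $S$ in $\cA(Nx)$. The group $\Inn(K)$ acts trivially on $V$ and transitively on the simple factors. So $H$ and $\cA(Nx)$ have the same image in $\GL(V)$.

The group $N$ is the central product of $Z$ and the conjugates of $\hS$ under $\langle x\rangle$. Hence an $x$-invariant $\theta\in\IBr(N\mid\la)$ is determined by its constituent on $\hS$. It follows that
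\begin{equation}\label{eq-triv}
\text{a $\sigma$-element of $H$ that fixes $\IBr(\hS)$ pointwise acts trivially on $V$.}
\end{equation}

Let $U=M\langle u\rangle\le H$ with $M=\rO_\sigma(U)$. By Lemmas~\ref{lem-aut}(ii) and~\ref{lem-pr}, it suffices to find $H_0\unlhd H$ such that $H/H_0$ is cyclic and
$$T_1=\rO^\ell(M\cap H_0)$$
is unimodular. Let $\bar H$ be the group of permutations of $\IBr(\hS)$ induced by $H$.

Suppose first that
\begin{equation}\label{eq-easy}
\text{$\bar H$ has a normal $\pi(S)$-subgroup with cyclic quotient,}
\end{equation}
and let $H_0$ be the preimage of this subgroup. Then $M\cap H_0$ acts on $\IBr(\hS)$ as an $\ell$-group. By \eqref{eq-triv}, $T_1$ acts trivially on $V$, so it is unimodular. If $\cH=1$, then \eqref{eq-easy} holds by Lemma~\ref{lem-aut}(i), and the proof is complete.

Now let $\cH$ be arbitrary. If $\Aut(\hS)$ is a $\pi(S)$-group, then so is $\Aut(\hS)\times\{\pm1\}$, and \eqref{eq-easy} holds again. So assume that $\hS$ has an automorphism of prime order not dividing $|S|$. Then $S$ is of Lie type. Among the groups with an exceptional Schur multiplier \cite[Table~6.1.3]{GLS98}, only ${}^2\mathsf B_2(8)$ has such an automorphism, and this automorphism does not lift to a double cover. As $\ZZ(\hS)$ is cyclic, $\hS$ is therefore a central quotient of a quasi-simple group $\bG^F$. Here $\bG$ is simple and simply connected, of characteristic $p$ say, and $F$ is a Steinberg endomorphism.

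Suppose $p=\ell$. The standard field endomorphism of $\bG$ sends each semisimple element $g$ to a conjugate of $g^\ell$. Centralizers of semisimple elements are connected, so for $g\in\bG^F$ the two are conjugate in $\bG^F$. Hence $\ell$ acts on $\IBr(\bG^F)$ as an automorphism does, and $\bar H$ is a section of $\Aut(S)\times\{\pm1\}$. Once more \eqref{eq-easy} holds.

Finally suppose $p\ne\ell$. Let $H_0$ be the preimage of the group $J\le\Aut(S)$ of Lemma~\ref{lem-aut}(i). Then $M\cap H_0$ acts on $S$ as an $\ell$-group, so $T_1$ centralizes $S$ and $\hS$. The image of $T_1$ in $(\Z/e\Z)^\times$ is both a $\sigma$-group and an $\ell'$-group, so its order is prime to $e|S|$. Being an odd order subgroup of $\langle-1,\ell\rangle$, it is cyclic. Choose $\gamma\in T_1$ mapping to a generator. By \eqref{eq-triv}, $T_1$ and $\langle\gamma\rangle$ have the same image in $\GL(V)$. So $T_1$ is unimodular by Lemma~\ref{lem-Lie} below.
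\end{proof}

\begin{lem}\label{lem-Lie}
In the notation of Step~2, assume that $\hS$ is a central quotient of $\bG^F$ as above, with $p\ne\ell$. Let $\gamma=(\alpha,k)\in H$ be a $\sigma$-element such that $\alpha$ centralizes $\hS$ and the order of $k$ is prime to $e|S|$. Then $\langle\gamma\rangle$ is unimodular.
\end{lem}

We prove this in \S\ref{sec-Lie}. It is not needed when $\cH=1$.

\section{The permutation lemma}\label{sec-main}

\subsection{A relative version}
Let $Z$ be a central $\ell'$-subgroup of a finite group $G$ such that $G/Z$ is an almost $\sigma'$-group, and let $\la\in\Irr(Z)$. Let $V(G,\la)$ be the complex span of $\IBr(G\mid\la)$. It consists of the class functions $f$ on $G_{\ell'}$ with $f(zg)=\la(z)f(g)$ for $z\in Z$. Let $\cA(G,\la)$ be the stabilizer of $Z$ and $\la$ in $\Aut(G)\times\cH$.

We consider two sets of lines in $V(G,\la)$. The set $X(G,\la)$ consists of the lines spanned by the irreducible Brauer characters. The set $Y(G,\la)$ consists of the lines of functions supported on the preimage of a single class of $G/Z$.

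The group $\rO_\sigma(Z)$ is a central Hall subgroup of $G$. So it is a direct factor with a characteristic complement, and restriction to this complement identifies all the objects just defined. We may therefore always assume that $G$ itself is an almost $\sigma'$-group. In particular, $X(G,\la)$ and $Y(G,\la)$ are frames.

\begin{thm}\label{thm-rel}
We have $X(G,\la)\sim Y(G,\la)$ for $\cA(G,\la)$.
\end{thm}

\begin{proof}
We drop $(G,\la)$ from the notation and use induction on $|G:Z|$. If $G=Z$, then $X=Y$. Otherwise let $N/Z$ be a minimal non-trivial characteristic subgroup of $G/Z$. It is abelian or a direct product of non-abelian simple groups. We construct a third frame $W$ of $V$ with $Y\sim W\sim X$.

\smallskip
\emph{Step 1: definition of $W$.} Write $V=\bigoplus V_x$, with one summand for each $\ell$-regular class of $G/N$. Here $x\in G_{\ell'}$ represents the class, and $V_x$ consists of the functions supported on its preimage. Let $G_x$ and $\cA_x$ be the stabilizers of $Nx\in(G/N)_{\ell'}$ in $G$ and $\cA$. Restriction to $Nx$ is an $\cA_x$-isomorphism
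$$V_x\xrightarrow{\ \sim\ }V(Nx)^{G_x}.$$
It identifies the lines of $Y$ in $V_x$ with $Y(Nx)/G_x$. Let $W$ be the frame whose lines in $V_x$ correspond to $X(Nx)/G_x$.

By Propositions~\ref{prop-ab} and~\ref{prop-nonab}, we have $X(Nx)\sim Y(Nx)$ for $\cA_x$. The image of $G_x$ in $\cA_x$ is a normal almost $\sigma'$-subgroup. So Proposition~\ref{prop-def} gives $X(Nx)/G_x\sim Y(Nx)/G_x$. The group $\cA$ permutes the classes of $G/N$, the class of $Nx$ has stabilizer $\cA_x\Inn(G)$, and $\Inn(G)$ acts trivially on $V$. Inducing and summing over the orbits gives $W\sim Y$.

\smallskip
\emph{Step 2: Clifford theory.} We also have $V=\bigoplus V^\theta$, where $\theta$ runs over representatives of the $G$-orbits on $\IBr(N\mid\la)$ and $V^\theta$ is the span of $\IBr(G\mid\theta)$. Fix $\theta$ and a representation $\cD\colon N\to\GL_d(\overline\F_\ell)$ affording it. Put
$$\widehat G=\{(g,P)\in G_\theta\times\GL_d(\overline\F_\ell)\mid(\det P)^{|N|}=1,\ P\cD(a)P^{-1}=\cD(gag^{-1})\text{ for all }a\in N\}.$$
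By Schur's lemma, this is a central extension of $G_\theta$ by a finite $\ell'$-group $Z^*$ of scalars. It has the normal subgroup $N^\circ=\{(a,\cD(a))\mid a\in N\}$. The Brauer character $\tilde\theta$ of $(g,P)\mapsto P$ extends $\theta$, viewed as a Brauer character of $N^\circ$.

Let $G^*=\widehat G/N^\circ$, a central extension of $G_\theta/N$ by $Z^*$. Let $\la^*$ be the inverse of the character of $Z^*$ lying below $\tilde\theta$. By Gallagher's theorem and the Clifford correspondence, the map
$$\Psi\colon V(G^*,\la^*)\to V^\theta,\qquad f\mapsto\Ind_{G_\theta}^G(\tilde\theta f)$$
is an isomorphism sending $\IBr(G^*\mid\la^*)$ onto $\IBr(G\mid\theta)$.

Let $(\alpha,k)\in\cA$ fix $\theta$. There is an automorphism $\Phi$ of $\GL_d(\overline\F_\ell)$ that raises all eigenvalues to the power $k^{-1}$, namely a field automorphism followed, if $k<0$, by inverse transpose. The representations $\Phi\circ\cD$ and $\cD\circ\alpha$ have the same Brauer character. After composing $\Phi$ with an inner automorphism, we may assume that they are equal. Then
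$$\hat\alpha(g,P)=(\alpha(g),\Phi(P))$$
is an automorphism of $\widehat G$ stabilizing $N^\circ$ and $Z^*$, and $(\hat\alpha,k)$ fixes $\tilde\theta$. So $(\hat\alpha,k)$ gives an element of $\cA(G^*,\la^*)$, which $\Psi$ intertwines with $(\alpha,k)$. Since $|G^*:Z^*|<|G:Z|$, induction yields
\begin{equation}\label{eq-step2}
\Psi(X(G^*,\la^*))\sim\Psi(Y(G^*,\la^*))\quad\text{for }\cA_\theta .
\end{equation}

\smallskip
\emph{Step 3: $\Psi(Y(G^*,\la^*))$ is contained in $W$.} Let $f$ span a line of $Y(G^*,\la^*)$. Then $\tilde\theta f$ is supported on the preimage of one class of $G_\theta/N$, say that of $Nx$, with $x$ $\ell$-regular. So $\Psi(f)\in V_x$. Every element of $\IBr(G_\theta\mid\theta)$ restricts to $N\langle x\rangle$ as a sum of extensions of $\theta$. Hence the restriction of $\tilde\theta f$ to $Nx$ lies in $D_\theta$.

Extend $\tilde\theta f$ by zero, so that $\Psi(f)=\sum_{g\in G/G_\theta}{}^g(\tilde\theta f)$. The term ${}^g(\tilde\theta f)$ vanishes on $Nx$ unless $g\in G_xG_\theta$, and for $g\in G_x$ its restriction lies in ${}^gD_\theta$. Thus the restriction of $\Psi(f)$ to $Nx$ is a non-zero $G_x$-fixed vector in the span of one $G_x$-orbit on $X(Nx)$. This means that $\Psi(f)$ spans a line of $W$.

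\smallskip
By Step~3 and a count of dimensions, $W$ is the union of the frames $\Psi(Y(G^*,\la^*))$ as $\theta$ varies. Likewise $X$ is the union of the frames $\Psi(X(G^*,\la^*))$. The $G$-orbit of $\theta$ has stabilizer $\cA_\theta\Inn(G)$ in $\cA$. Inducing \eqref{eq-step2} and summing over the $\cA$-orbits gives $X\sim W$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm-sharp} and~\ref{thm-gal}]
Let $G$ be a $(\pi\cup\{\ell\})$-group and suppose that $E$ is cyclic modulo $\sigma=\pi'$. Apply Theorem~\ref{thm-rel} with $Z=1$, taking $\cH=1$ for Theorem~\ref{thm-sharp} and $\cH=\langle-1,\ell\rangle$ for Theorem~\ref{thm-gal}. The two frames come from the $E$-sets $\IBr(G)$ and $\Cl_{\ell'}(G)$. Every subgroup $U\le E$ has the form $M\langle u\rangle$ with $M=\rO_\sigma(U)$, and $t_{M,u}$ counts its fixed points. So every subgroup has equally many fixed points on the two sets. By Burnside's theorem on marks, they are isomorphic $E$-sets.

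It remains to show that (ii) implies (i) in Theorem~\ref{thm-sharp}. Let $r\in\pi$. Taking for $G$ a finite $\F_rE$-module $V$, we get $\dim V^E=\dim(V^*)^E$. Let $P$ be the projective cover of the trivial $\F_rE$-module. Each non-zero quotient $V$ of $P$ has $\dim(V^*)^E=1$, hence $\dim V^E=1$. It follows that all composition factors of $P$ are trivial, so $\rO^r(E)$ acts trivially on $P$. As $P$ is projective, $\rO^r(E)$ is an $r'$-group.

Thus $Q=E/\rO_{r'}(E)$ is an $r$-group and $P=\F_rQ$. Let $\mathfrak r$ be the radical of $\F_rQ$. The fixed points of $E$ on $P/\mathfrak r^2$ contain $\mathfrak r/\mathfrak r^2$, which is isomorphic to the Frattini quotient of $Q$. So $Q$ is cyclic. Finally, $\rO_{\pi'}(E)=\bigcap_{r\in\pi}\rO_{r'}(E)$. Hence $E/\rO_{\pi'}(E)$ embeds in a product of cyclic groups of coprime orders, and it is cyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-nav} and Corollary~\ref{cor-gal}]
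Put $C=\C_G(A)$. By \cite[Cor.~13.10]{Is76}, intersecting with $C$ is a bijection from the $A$-stable classes of $G$ to the classes of $C$. It preserves element orders. Theorem~\ref{thm-sharp}, with $\pi=\pi(G)\setminus\{\ell\}$ and $E=A$, therefore gives
$$|\IBr_A(G)|=|\Cl_{\ell'}(G)^A|=|\Cl_{\ell'}(C)|=|\IBr(C)|.$$

In the situation of Corollary~\ref{cor-gal}, the group $AE$ is cyclic modulo $\pi'$. Applying Theorem~\ref{thm-gal} to $G$ and to $C$ gives isomorphisms of $E$-sets
$$\IBr_A(G)\cong\Cl_{\ell'}(G)^A\cong\Cl_{\ell'}(C)\cong\IBr(C).$$
For the last assertion take $E=\langle\ell\rangle\le\cH_G$. An irreducible $\overline\F_\ell$-representation can be realized over $\F_{\ell^i}$ exactly when $\ell^i$ fixes its Brauer character.
\end{proof}

\section{Groups of Lie type in non-defining characteristic}\label{sec-Lie}

\subsection{A spanning set on a coset}
Let $\bG$ be a semisimple simply connected group over $\overline\F_p$, where $p\ne\ell$. Let $F$ be a Steinberg endomorphism, $G=\bG^F$, and $(\bG^*,F)$ a dual pair. Let $\rho$ be a set of primes containing $2$, $3$, $5$, $p$, $\ell$ and the prime divisors of $|\ZZ(\bG)|$. Let $\cE$ be the union of the rational Lusztig series $\cE(G,s)$, where $s$ runs over the semisimple $\rho$-elements of $\bG^{*F}$.

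Let $\bL$ be an $F$-stable Levi complement of a parabolic subgroup $\bP$ with unipotent radical $\bV$. The associated Deligne--Lusztig variety is
$$\bY=\{y\bV\in\bG/\bV\mid y^{-1}F(y)\in\bV\cdot F(\bV)\}.$$
We take cohomology with coefficients in $\overline\Q_r\cong\CC$, for a prime $r\nmid|G|$. We use the following results.
\begin{enumerate}[\rm(L1)]
\item $\cE$ is a union of $\ell$-blocks \cite[Thm.~2.2]{BM89}.
\item The centralizer of a $\rho'$-element of $G$ in $\bG$, or of $\bG^{*F}$ in $\bG^*$, is connected and is a Levi subgroup \cite[Prop.~13.16]{CE04}.
\item If a module $W$ affords a character in $\cE(\bL^F,s)$, then all constituents of each $H^i_c(\bY)\otimes_{\bL^F}W$ lie in $\cE(G,s)$. If moreover $\C_{\bG^*}(s)\le\bL^*$, these modules vanish for $i\ne\dim\bY$, and in degree $\dim\bY$ they give a bijection $\cE(\bL^F,s)\to\cE(G,s)$ \cite[Thms.~11.4 and~11.8]{BR03}.
\item An automorphism of finite order of $\bY$ has Lefschetz number zero if its $p'$-part has no fixed point \cite[Thm.~3.2]{DL76}.
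\end{enumerate}

\begin{prop}\label{prop-GH}
\begin{enumerate}[\rm(i)]
\item If $\chi\in\cE$, $g\in G$ and $j$ is prime to the order of $g_{\rho'}$, then $\chi(g_\rho g_{\rho'}^j)=\chi(g)$.
\item Let $\xi$ be an automorphism of the algebraic group $\bG$ that commutes with $F$ and whose order is a $\rho$-number. Let $\tG=G\rtimes\langle\xi\rangle$. On the $\rho$-elements of $G\xi$, every $\tilde\chi\in\Irr(\tG)$ agrees with an $\cO$-linear combination of irreducible characters of $\tG$ lying over $\cE$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By (L2), $\bL=\C_\bG(g_{\rho'})$ is a Levi subgroup. It contains the centralizer of the semisimple part of $g_\rho g_{\rho'}^j$. By the character formula \cite[Prop.~12.2]{DM91}, $\chi$ and its Lusztig restriction ${}^*R_\bL^\bG\chi$ agree at $g_\rho g_{\rho'}^j$. By (L3) and adjunction, the constituents of ${}^*R_\bL^\bG\chi$ lie in series of $\rho$-elements. So they have the central $\rho'$-element $g_{\rho'}$ of $\bL^F$ in their kernel. Hence $\chi(g_\rho g_{\rho'}^j)={}^*R_\bL^\bG\chi(g_\rho)$, which does not depend on $j$.

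(ii) We may assume that $\tilde\chi$ extends some $\chi\in\Irr(G)$, since otherwise it vanishes on $G\xi$. Say $\chi\in\cE(G,st)$, where $s$ and $t$ are the $\rho$-part and the $\rho'$-part of $st$. Let $\bL$ be an $F$-stable Levi subgroup dual to $\C_{\bG^*}(t)$. Let $\hat t$ be the linear character of $\bL^F/[\bL,\bL]^F$ given by $t$. For an $F$-stable maximal torus $\bT\le\bL$ and a root $\beta$ with respect to $\bT$, let $n_\beta\in\bT^F$ be the image of $\beta^\vee$ under the norm map. By duality,
\begin{equation}\label{eq-roots}
\beta\text{ is a root of }\bL\iff\hat t(n_\beta)=1 .
\end{equation}

\emph{A stable Levi subgroup.} Every pair $(\bT,\theta)$ with $\langle\chi,R_\bT^\bG\theta\rangle\ne0$ is $G$-conjugate to one with $\bT\le\bL$ and $\theta_{\rho'}=\hat t|_{\bT^F}$, such that $(\bT,\theta_\rho)$ belongs to the series of $s$ in $\bL$. Such a pair determines $\bL$, by \eqref{eq-roots}, and it then determines $\hat t$ and $\cE(\bL^F,s)$. Since $\xi$ fixes $\chi$, some $\eta\in G\xi$ therefore stabilizes $\bL$, $\hat t$ and $\cE(\bL^F,s)$. We replace $\eta$ by its $\rho$-part, which also lies in $G\xi$. Let $m$ be the order of $\eta$.

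\emph{A stable parabolic subgroup.} Let $\mathcal X$ be the lattice of algebraic characters of $\bL$, that is, of the torus $\bL/[\bL,\bL]$. Fix an embedding $\overline\F_p^\times\to\CC^\times$. Then $\hat t$ is the restriction of some $\mu_0\in\mathcal X$. The sum $\mu$ of the $\eta^i\mu_0$ for $0\le i<m$ lies in $\mathcal X^\eta$ and restricts to $\hat t^m$.

Suppose that a coroot $\beta^\vee$ is orthogonal to $\mathcal X^\eta$. Then it is orthogonal to every $\mu\circ F^i$, so $\mu(n_\beta)=1$. As $m$ is prime to the order of $\hat t$, we get $\hat t(n_\beta)=1$, and $\beta$ is a root of $\bL$. Hence there is $\mu_1\in\mathcal X^\eta$ with $\langle\mu_1,\beta^\vee\rangle\ne0$ for all roots $\beta$ outside $\bL$. The roots with $\langle\mu_1,\beta^\vee\rangle\ge0$ define a parabolic subgroup $\bP$ with Levi complement $\bL$. It does not depend on the choice of the maximal torus of $\bL$, so it is $\eta$-stable.

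\emph{Lusztig induction on the coset.} Put $\tL=\bL^F\langle\eta\rangle\le\tG$. As $\N_\bG(\bP)\cap\N_\bG(\bL)=\bL$, we have $\tL\cap G=\bL^F$. The group of pairs $(g,h)\in\tG\times\tL$ with $gh^{-1}\in G$ acts on $\bY$ by $y\bV\mapsto gyh^{-1}\bV$. So if an $\tL$-module $W$ affords $\vartheta$, then each $H^i_c(\bY)\otimes_{\bL^F}W$ is a $\tG$-module. The alternating sum of these modules has character
$$R(\vartheta)(g)=\frac1{|\bL^F|}\sum_{h\in\tL\cap Gg}\Lef\bigl((g,h),\bY\bigr)\,\vartheta(h).$$

By (L3), there is a unique $\psi\in\cE(\bL^F,s)$ such that $\hat t\psi$ corresponds to $\chi$. By uniqueness $\psi$ is $\eta$-invariant, so it extends to $\tilde\psi\in\Irr(\tL)$. Also $\hat t$ extends to a linear character $\tilde t$ of $\tL$ of $\rho'$-order. By (L3), $\pm R(\tilde t\tilde\psi)$ is an extension of $\chi$. So on $G\xi$ it equals $\tilde\chi$ up to a root of unity. Again by (L3), all constituents of $R(\tilde\psi)$ lie over $\cE$.

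It remains to check that $R(\tilde t\tilde\psi)(g)=R(\tilde\psi)(g)$ for each $\rho$-element $g$. Consider the term of the sum indexed by $h$. If $h$ is a $\rho$-element, then $\tilde t(h)=1$. Otherwise the $\rho'$-part of $(g,h)$ is $(1,h_{\rho'})$, with $1\ne h_{\rho'}\in\bL^F$. This element has no fixed point on $\bY$, and it is a power of the $p'$-part of $(g,h)$. So the term vanishes by (L4).
\end{proof}

\subsection{Proof of Lemma~\ref{lem-Lie}}
Put $G=\bG^F$, and let $\iota\colon G\to\hS$ be the quotient map. Automorphisms of $S$ lift uniquely to $G$. Both $|X^\gamma|$ and $|Y^\gamma|$ equal the trace of $\gamma$ on $V$. So it suffices to show that $\pr_{\langle\gamma\rangle}$ maps $\Lambda\cap\CC X^\gamma$ onto $\Lambda\cap\CC Y^\gamma$, and we may assume $Y^\gamma\ne\emptyset$. Let $\Omega\subseteq Nx$ be the union of the supports of the lines in $Y^\gamma$. We must prove the following.
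\begin{equation}\label{eq-goal}
\text{On $\Omega$, each $\hat\theta$ agrees with an $\cO$-linear combination of $\hat\theta_j$ with $\gamma\theta_j=\theta_j$.}
\end{equation}
Here $\theta$ and the $\theta_j$ are $x$-invariant elements of $\IBr(N\mid\la)$.

\smallskip
\emph{The set $\rho$.} Let $\rho'$ be the set of primes $r\mid e$ with $k\not\equiv1\bmod r$, and let $\rho$ be its complement. The order of $k$ is prime to $e$. So an element $g$ of order dividing $e$ satisfies $g^k=g_\rho g_{\rho'}^k$, and $g^k=g$ holds exactly when $g$ is a $\rho$-element.

If $r\in\rho'$, then $r\ne\ell$, and $r-1$ has a prime divisor $r_0$ not dividing $|S|$. Since $r_0$ is odd, $r\ge7$. Since $p-1$ divides $|G|$, we have $r\ne p$. If $r$ divided $|\ZZ(\bG)|$, then $\bG$ would have type $\mathsf A_{m-1}$ with $r\mid m$. Then $S$ would involve the alternating group of degree $m>r_0$, which is impossible. So $\rho$ satisfies the assumptions of the previous subsection.

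\smallskip
\emph{Making automorphisms algebraic.} By \cite[Thm.~2.5.1]{GLS98} we may take $F=F_0^f\tau$, where $F_0$ is a Steinberg endomorphism and $\tau$ is a graph automorphism commuting with it. We can do this so that $\Aut(G)$ is generated by $F_0$, the inner-diagonal automorphisms, and the graph automorphisms commuting with $F_0$ and $\tau$. (When $\bG$ has an exceptional isogeny, we take it as $F_0$.) On the product of $f$ copies of $\bG$ define
$$\kappa(g_1,\dots,g_f)=(\tau(g_f),g_1,\dots,g_{f-1}).$$
The first projection identifies the fixed points of the Steinberg endomorphism $F_0\kappa$ with $G$, and $\kappa$ acts on them as $F_0^{-1}$. We replace $(\bG,F)$ by this product and $F_0\kappa$. Then all automorphisms of $G$ are induced by a finite group of algebraic automorphisms of $\bG$ commuting with $F$. We define $\cE$ with respect to the new pair. By (L1) and Proposition~\ref{prop-GH}(i), every irreducible Brauer character in a block contained in $\cE$ is fixed by $k$.

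\smallskip
\emph{The set $\Omega$.} For $g\in K$, let $\nu(g)\in\Aut(S)$ be the automorphism induced by $g^n$. If $g\in\Omega$, then $\alpha(g)^k$ is $N$-conjugate to $g$ modulo $Z$. Since $\alpha$ centralizes $S$, it follows that $\nu(g)^k$ is $S$-conjugate to $\nu(g)$. The order of $k$ is prime to $|S|$, so $\nu(g)^k=\nu(g)$. Hence $\nu(g)$ is a $\rho_0$-element, where $\rho_0=\rho\setminus\{\ell\}$.

We may assume $x\in\Omega$. Choose an algebraic automorphism $\xi$ of $\rho_0$-order that commutes with $F$ and induces $\nu(x)$, and put $\tG=G\rtimes\langle\xi\rangle$. As $x$ permutes the simple factors cyclically, each element of $\Omega$ is $N$-conjugate modulo $Z$ to some $\iota(g)x$ with $g\in G$. The automorphism $\nu(\iota(g)x)$ is induced by $g\xi$. So the $\rho_0'$-part of $g\xi$ lies in $\ZZ(G)$, and $\iota(\ZZ(G))\le Z$. We can therefore choose $g$ so that $g\xi$ is a $\rho_0$-element. It is enough to check \eqref{eq-goal} on these elements $\iota(g)x$.

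\smallskip
\emph{Descent to one factor.} Taking the constituent on $\hS$ and inflating gives a bijection $\theta\mapsto\vartheta$. It goes from the $x$-invariant elements of $\IBr(N\mid\la)$ to the $\xi$-invariant elements of $\IBr(G)$ that lie over the character $\la\circ\iota$ of $\ZZ(G)_{\ell'}$. If $k$ fixes $\vartheta$, then $\gamma$ fixes $\theta$. Let $\hat\vartheta$ be an extension of $\vartheta$ to $\tG$, afforded by a module $W$. We claim that there is a root of unity $\varepsilon_\theta$ such that
\begin{equation}\label{eq-norm}
\hat\theta(\iota(g)x)=\varepsilon_\theta\,\hat\vartheta(g\xi)
\end{equation}
whenever both arguments are $\ell$-regular.

To see this, let $c$ be the $n$-cycle shifting coordinates to the right, and let $\tG\wr\langle c\rangle$ act on $W^{\otimes n}$. The homomorphism
$$G^n\to N,\qquad(g_1,\dots,g_n)\mapsto\prod_i{}^{x^{i-1}}\iota(g_i)$$
intertwines conjugation by $y=(\xi,1,\dots,1)c$ with conjugation by $x$. It pulls $\theta$ back to the Brauer character of $W^{\otimes n}$. By Schur's lemma, $\hat\theta$ is afforded by $W^{\otimes n}$, with $x$ acting as a scalar multiple of $y$. Then $\iota(g)x$ acts as the same multiple of $(g\xi,1,\dots,1)c$. The Brauer character of $W^{\otimes n}$ at this element is $\hat\vartheta(g\xi)$, as one sees by lifting the representation of the $\ell'$-group $\langle g\xi\rangle\wr\langle c\rangle$ to characteristic zero. This proves \eqref{eq-norm}.

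\smallskip
\emph{Conclusion.} The Brauer character $\hat\vartheta$ is an integral combination of restrictions of ordinary characters of $\tG$. Apply Proposition~\ref{prop-GH}(ii) to these, and decompose the resulting characters into irreducible Brauer characters. Those that do not restrict irreducibly to $G$ vanish on $G\xi$. So on the $\rho_0$-elements of $G\xi$ we obtain
$$\hat\vartheta=\sum_ja_j\hat\vartheta_j,\qquad a_j\in\cO,$$
where each $\vartheta_j\in\IBr(G)$ is $\xi$-invariant and lies in a block contained in $\cE$. In particular, each $\vartheta_j$ is fixed by $k$.

The set of $\rho_0$-elements of $G\xi$ is stable under multiplication by the normal $\rho_0$-subgroup $\ZZ(G)_{\ell'}$. Comparing isotypic components for this group, we may discard the terms for which $\vartheta_j$ does not lie over $\la\circ\iota$. Now \eqref{eq-norm} gives \eqref{eq-goal}. This proves Lemma~\ref{lem-Lie} and completes the proof of Theorem~\ref{thm-gal}. \qed

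\end{document}
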